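# The homology and the Malcev Lie algebra of the twist group of a handlebody

Claude

*Autonomous unpublished manuscript*

**Abstract.** The twist group of a handlebody of genus $g\ge2$ is the kernel of the map from the handlebody group to $\mathrm{Out}(F_g)$. It is the fundamental group of Schottky space. We compute its integral homology in all degrees: the homology is free abelian, it is generated by tori of commuting Dehn twists, and the lantern relation is the only relation.

We also give an explicit quadratic presentation of its Malcev Lie algebra, and show that the handlebody group splits over $\mathrm{Out}(F_g)$ after Malcev completion of the kernel. Both results come from gluing a root-free description of the Batalin–Vilkovisky operad over Outer space.

## 1. Introduction

### 1.1. Twist groups

Let $V$ be a handlebody of genus $g\geq2$ with $b\in\{0,1\}$ marked discs on its boundary. Let $\mathsf H$ be the group of isotopy classes of its orientation-preserving diffeomorphisms fixing the marked disc pointwise. The action on $\pi_1V=F_g$ gives an exact sequence
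$$1\to \mathsf{Tw}\to\mathsf H\to\mathsf A\to1,$$
where $\mathsf A=\mathrm{Out}(F_g)$ for $b=0$ and $\mathsf A=\mathrm{Aut}(F_g)$ for $b=1$. Luft [Lu] showed that the *twist group* $\mathsf{Tw}$ is generated by Dehn twists along meridians. For $b=0$, the quotient of Teichmüller space by $\mathsf{Tw}$ is the space of marked Schottky groups [He], which is therefore a $K(\mathsf{Tw},1)$.

The twist group is the handlebody counterpart of the Torelli group. Hain [Hai] found the Malcev Lie algebra of the Torelli group, whose higher homology remains largely unknown.

Less is known about $\mathsf{Tw}$. McCullough [Mc1] proved that it is not finitely generated. Faes and Massuyeau [FM] developed Johnson homomorphisms for it when $b=1$, and deduced that every lower central quotient is infinitely generated. Habiro and Massuyeau [HM] represented $\mathsf H$ by Jacobi diagrams with beads.

For the whole group $\mathsf H$, Giansiracusa [Gi] expressed the homology as a graph complex built from the cyclic BV operad; see also [HP, BBW, PW]. To our knowledge, for $g\ge3$ no homology group of $\mathsf{Tw}$ of positive degree had been determined, and no presentation of its Malcev Lie algebra was known.

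### 1.2. An outline of main results

Let $\Sigma$ be $\partial V$ minus the interior of the marked disc, and let $N$ be the double of $V$ along $\Sigma$. Thus $N$ is $\#^g(S^1\times S^2)$ minus $b$ open balls. A *sphere* is an isotopy class of embedded 2-spheres in $N$ which bound no ball; the boundary of $N$ is allowed. A *system* is a set of spheres with disjoint representatives. Meridian discs double to spheres.

A *lantern* $P\subset N$ is an embedded four-holed 3-sphere whose boundary components $S_1,\dots,S_4$ bound no balls. They need not be pairwise non-isotopic. If $S_{ij}\subset P$ separates $S_i,S_j$ from the other two, put
$$\lambda(P)=S_{12}+S_{13}+S_{23}-S_1-S_2-S_3-S_4 .$$

Let $\mathsf B_q$ be the abelian group generated by alternating symbols $\sigma=Q_1\wedge\dots\wedge Q_q$ of pairwise disjoint spheres, modulo the relations
$$\sigma'\wedge\lambda(P)=0\tag{1}$$
for all symbols $\sigma'$ of length $q-1$ which can be made disjoint from $P$. A symbol with a repeated sphere is zero.

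**Main Theorem.** *Lift a symbol $\sigma$ to $q$ disjoint discs, and take the class of the torus spanned by their Dehn twists. This defines an isomorphism*
$$\mathsf B_q\xrightarrow{\ \cong\ }H_q(\mathsf{Tw};\mathbb Z)\qquad\text{for all }q\geq 0,$$
*and these groups are free abelian.*

Let $\mathfrak t$ be the graded Lie algebra over $\mathbb Q$ with one generator $t_S$ of degree 1 for each sphere, and relations
$$[t_S,t_{S'}]=0\ \ \text{for disjoint }S,S',\qquad t_{\lambda(P)}=0\ \ \text{for every lantern }P.$$
The group $\mathsf A$ acts on it by permuting spheres.

**Theorem B.**

1. *The graded Lie algebra of the lower central series of $\mathsf{Tw}$, tensored with $\mathbb Q$, is $\mathfrak t$.*
2. *There is a homomorphism $\mathsf H\to\exp(\hat{\mathfrak t})\rtimes\mathsf A$ over $\mathsf A$ whose restriction to $\mathsf{Tw}$ is the rational Malcev completion.*

### 1.3. Why cyclic operads, and why hyperedges?

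The stabilizer in $\mathsf{Tw}$ of a system of discs cutting $V$ into balls is assembled from genus zero moduli spaces, one for each vertex of the dual graph. That graph has loops, so its vertices have no preferred outputs. The local models must therefore treat all marked points alike.

Merkulov [M] builds such a model of the BV operad from the symmetric two-point propagators $\alpha_{ij}$ of Giansiracusa and Salvatore [GS]. His key idea is to treat the three-point form $\Omega_{ijk}$ as an object in its own right, a *hyperedge*. He then computes cohomology by removing one labelled vertex at a time.

We use the same propagators and three-point forms in §3, where we write the curvature of a root-free connection as a sum over hyperedges, and it vanishes because a cycle is paired with a coboundary. In §6 we similarly remove one leaf at a time, after using the cyclic symmetry to move the root to a leaf selected by the geometry of Outer space. Logarithmic forms make internal vertices unnecessary, and no theorem of [M] is needed.

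The genus zero analysis in §3 follows Drinfeld [Dr] and Deligne [De]; compare [BK, Ch. 6] and the cyclic formality theorem of [CIW]. The filtration in §5 is that of Culler and Vogtmann [CV, V], and the case $q=0$ of Theorem 5.2 is their contractibility theorem. Uncrossing of cuts is a standard tool in network design [WGMV].

### 1.4. Some notation

We write $[n]=\{1,\dots,n\}$. A *split* of a finite set $I$ is a partition into two parts with at least two elements each, and we name it by either part. A *tree* on $I$ is a set of pairwise compatible splits. Homology has integer coefficients, and a hat denotes degree completion.

## 2. Discs, spheres and the cyclic BV operad

### 2.1. Simple systems

A system of spheres or discs is *simple* if it has no boundary-parallel member and cuts the manifold into simply connected *pieces*. Let $K$ and $\mathcal S$ be the posets of simple sphere systems and simple disc systems. We use three known facts.

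* **(a)** Taking dual graphs identifies $K$ with the poset of marked graphs of rank $g$ with $b$ legs and all vertices at least trivalent [Hat].
* **(b)** The simple sphere systems containing a given system of non-boundary spheres form a connected poset. This follows from the contractibility of the outer spaces of the complementary pieces [Hat, HV].
* **(c)** The poset $\mathcal S$ is contractible [Gi]; see also [Mc2, PW].

### 2.2. Lemma

*Doubling identifies $\mathcal S/\mathsf{Tw}$ with $K$. The stabilizer $G_D\subset \mathsf{Tw}$ of $D\in\mathcal S$ consists of the mapping classes of $\Sigma$ which preserve each curve of $\partial D$ and each of its sides.*

*Proof.* Every marked graph can be thickened to a handlebody, and $\mathsf H\to\mathsf A$ is onto. So doubling is surjective.

The pieces of a disc system are balls, so any isomorphism of dual graphs is induced by an element of $\mathsf H$. If the isomorphism respects markings, this element lies in $\mathsf{Tw}$.

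An automorphism of a graph in $K$ which is trivial in $\mathsf A$ is the identity. Conversely, a mapping class preserving the curves and their sides extends over the discs and balls, and acts trivially on the graph. ∎

### 2.3. Moduli spaces

For $|I|\ge3$ let $X_I$ be the space of distinct points $z_i\in\mathbb P^1$, $i\in I$, with nonzero tangent vectors $v_i$, modulo $PGL_2(\mathbb C)$. It is a trivial $(\mathbb C^*)^I$-bundle over $M_{0,I}$.

Let $D\in\mathcal S$, and let $I_v$ be the set of half-edges at a vertex $v$ of its dual graph. Put
$$X_D=\Big(\prod_vX_{I_v}\Big)\big/(\mathbb C^*)^D,$$
where the factor of an edge $\{x,y\}$ rescales $v_x$ and $v_y$ inversely. A point of $X_D$ is a nodal curve with a nonzero vector in $T_x\otimes T_y$ at each node.

Replacing the nodes by circles turns such a curve into a surface. A *marking* identifies this surface with $(\Sigma,\partial D)$ up to isotopy, compatibly with the dual graphs. The marked curves form the contractible universal cover $\tilde X_D$ of $X_D$, with deck group $G_D$ [BK, Gi].

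We also use the real oriented blow-up $M_I$ of $\overline M_{0,I}$ along its boundary [KSV]. It has a closed face $M_T$ for each tree $T$. The tangent circle bundles at the marked points are trivial over $M_I\simeq M_{0,I}$, and hence compatibly trivial over all faces. All these faces have free homology of finite rank.

### 2.4. Lemma

*Let $D$ double to $\Gamma\in K$. Then $H_q(G_D)$ is generated by the symbols $\sigma$ such that $\sigma\cup\Gamma$ is a system. The relations are those of (1) with $\sigma'$ disjoint from $\Gamma$ and $P$ inside a piece of $\Gamma$.*

*Proof.* By Getzler [Ge], the groups $H_*(X_I)$ form the BV operad. It is generated by the commutative product and $\Delta$, subject to $\Delta^2=0$ and the seven-term relation. This holds integrally: the homology of configuration spaces is free on the usual products of Lie words, and the Gerstenhaber identities follow from the BV relations without division.

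In cyclic form, a monomial is a tree whose edges, and possibly some of whose legs, carry $\Delta$. This is a symbol in the piece, and it represents the corresponding torus of twists. The seven-term relation is (1).

By the Künneth formula, passing to $X_D$ takes the tensor product over the pieces and identifies the two copies of $\Delta$ at the ends of each edge. ∎

### 2.5. Example: genus two

Let $g=2$ and $b=0$. Nonseparating spheres are the vertices of the Farey tessellation. Separating spheres correspond to its edges, and so do lanterns. The relations (1) eliminate exactly the symbols containing a separating sphere.

Thus $H_1,H_2,H_3$ have bases given by the vertices, edges and triangles of the tessellation. Likewise $\mathfrak t$ is the partially commutative Lie algebra of the Farey graph.

## 3. A flat connection built from hyperedges

Let $U$ be the completed enveloping algebra of $\mathfrak t\otimes\mathbb C$, and let $G=\exp(\widehat{\mathfrak t\otimes\mathbb C})\subset U$. In each degree, all $U$-valued functions below take values in a finite-dimensional space.

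### 3.1. Edges and hyperedges

Fix a piece of a simple system, with set of boundary spheres $I$. A proper nonempty subset $A\subset I$ determines a sphere, and hence an element $t_A=t_{I\setminus A}$. Put $t_\emptyset=t_I=0$ and
$$T_{ij}=\tfrac12(t_{\{i\}}+t_{\{j\}}-t_{\{i,j\}}),\qquad T_{ijk}=[T_{ij},T_{jk}].$$

By induction on $|A|$, the lantern relations give
$$t_A=\sum_{i\in A}t_{\{i\}}-2\sum_{\{i,j\}\subset A}T_{ij}.$$
Comparing $A=I$ with $A=I\setminus i$ gives $t_{\{i\}}=\sum_jT_{ij}$. Therefore
$$t_A=\sum_{i\in A,\ j\notin A}T_{ij}.\tag{2}$$

The elements $t_{\{i\}}$ commute with all $t_A$, and $[T_{ij},T_{kl}]=0$ for distinct $i,j,k,l$. Expanding $[T_{ij},t_{\{k\}}]=0$ and $[T_{ij},t_{\{j\}}]=0$ shows that
$$T_{ijk}\text{ is totally antisymmetric,}\qquad\sum_kT_{ijk}=0.\tag{3}$$

The functions $u_{ij}=v_iv_j/(z_i-z_j)^2$ are well defined on $X_I$. Put
$$\alpha_{ij}=\frac{d\log u_{ij}}{2\pi\mathrm i},\qquad\omega_I=\sum_{\{i,j\}}T_{ij}\,\alpha_{ij},\qquad\omega_D=\sum_v\omega_{I_v}.$$

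### 3.2. Lemma

*The form $\omega_D$ descends to $X_D$, and $d\omega_D=\omega_D\wedge\omega_D=0$.*

*Proof.* The value of $2\pi\mathrm i\,\omega_D$ on the vector field rescaling $v_x$ is $t_{\{x\}}$. The two ends of an edge give the same sphere, so the closed form $\omega_D$ descends.

Coefficients from different pieces commute. In one piece,
$$\omega_I\wedge\omega_I=\sum_{i<j<k}T_{ijk}\,\Omega_{ijk},\qquad\Omega_{ijk}=\alpha_{ij}\alpha_{jk}+\alpha_{jk}\alpha_{ki}+\alpha_{ki}\alpha_{ij}.$$
In an affine chart write $\alpha_{ij}=\eta_i+\eta_j-2w_{ij}$, where $2\pi\mathrm i\,\eta_i=d\log v_i$ and $2\pi \mathrm i\,w_{ij}=d\log(z_i-z_j)$. Arnold's identity for the $w_{ij}$ gives
$$\Omega_{ijk}=\beta_{ij}+\beta_{jk}+\beta_{ki},\qquad\beta_{ij}=\eta_i\eta_j+2w_{ij}(\eta_i-\eta_j)=-\beta_{ji}.$$
Hence $\omega_I\wedge\omega_I=\sum_{i<j}\big(\sum_kT_{ijk}\big)\beta_{ij}$, which is zero by (3). ∎

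Let $\mathrm{Sol}_D$ be the set of solutions $\Phi:\tilde X_D\to G$ of $d\Phi=\omega_D\Phi$. It is a right $G$-torsor.

### 3.3. Lemma

*For $D\subset D'$ there are isomorphisms of torsors $\mathrm{sp}:\mathrm{Sol}_D\to\mathrm{Sol}_{D'}$. They are transitive for $D\subset D'\subset D''$ and natural under $\mathsf H$.*

*Proof.* Partially compactify $X_D$ by letting its components degenerate to stable curves. The boundary has normal crossings. A larger system $D'$ determines a stratum, and $X_{D'}$ is the product of the punctured normal lines along that stratum.

Smooth a node $\{x,y\}$ by $zw=q$. If $i,j$ lie on the same side, $u_{ij}$ is unchanged. If they lie on opposite sides, direct substitution gives
$$u_{ij}=-u_{ix}u_{yj}\,(1+O(q)),$$
where the product $u_{ix}u_{yj}$ is linear in $q$.

Take a polydisc centred on the stratum of $D''$, with boundary coordinates $q_e$ for $e\in D''\setminus D$. By the last formula and (2),
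$$\omega_D=\rho+\omega_0,\qquad\rho=\sum_et_e\frac{dq_e}{2\pi\mathrm i\,q_e},$$
with $\omega_0$ holomorphic. Moreover, $\omega_{D'}$ is obtained by setting $q_e=0$ in $\omega_0$ for $e\in D'\setminus D$, and reading those $q_e$ in $\rho$ as normal coordinates.

There is a holomorphic $H=1+H_1+H_2+\cdots$ with $H(0)=1$ and $dH=\omega_DH-H\rho$. Indeed, by induction and flatness, $\omega_DH_{k-1}-H_{k-1}\rho$ is a closed logarithmic form. Its residues are constant and vanish at the origin, so it is holomorphic and can be integrated. The vanishing of the residues also says that $H$ commutes with $t_e$ on $\{q_e=0\}$. Thus every solution has the local form
$$\Phi=H\cdot\prod_eq_e^{\,t_e/2\pi\mathrm i}\cdot c,\qquad c\text{ constant}.\tag{4}$$

Given $p\in\tilde X_{D'}$, choose a smooth arc $p(\varepsilon)$ leaving the stratum with normal derivative $p$. The marking lifts the arc to $\tilde X_D$. Define
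$$(\mathrm{sp}\,\Phi)(p)=\lim_{\varepsilon\to0}\varepsilon^{-t}\,\Phi(p(\varepsilon)),\qquad t=\frac1{2\pi\mathrm i}\sum_{e\in D'\setminus D}t_e .$$

In each degree $\varepsilon^{\pm t}$ is a polynomial in $\log\varepsilon$. So the limit exists and is independent of the arc: it is obtained from (4) by setting $q_e=0$ in $H$ for $e\in D'\setminus D$. This description shows that $\mathrm{sp}\,\Phi$ solves the equation for $\omega_{D'}$ and that $\mathrm{sp}$ is transitive. The definition involves no coordinates, so it is natural. ∎

### 3.4. Proposition

*There is a homomorphism $Z:\mathsf H\to G\rtimes\mathsf A$ over $\mathsf A$ which sends the twist along a disc with double $S$ to a $G$-conjugate of $\exp(t_S)$.*

*Proof.* By Lemma 3.3, $D\mapsto\mathrm{Sol}_D$ is a local system of torsors on $\mathcal S$. By 2.1(c), its global sections form a $G$-torsor.

An element $\phi\in\mathsf H$ with image $\bar\phi\in\mathsf A$ acts on this torsor by $(\phi\Phi)(\phi p)=\bar\phi(\Phi(p))$. Fix a global section $\Phi$ and write $\phi\Phi=\Phi\, z(\phi)$. Then $z(\phi\psi)=z(\phi)\,\bar\phi(z(\psi))$, so $Z(\phi)=(z(\phi),\bar\phi)$ is a homomorphism.

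The twist along a disc of $D$, or along the marked disc, acts on $\tilde X_D$ by a full rotation of the corresponding tangent vector. Along this rotation $\omega_D=t_S\,d\theta/2\pi$. With the appropriate handedness of twists, $z$ therefore takes the value $\Phi(p)^{-1}\exp(t_S)\Phi(p)$. ∎

## 4. Theorem B follows from the Main Theorem

### 4.1. The graded Lie algebra

By the Main Theorem for $q=1$, twist classes satisfy the linear relations of $\mathfrak t$ and span $H_1(\mathsf{Tw})$. Disjoint spheres lift to disjoint discs by Lemma 2.2, and twists along disjoint discs commute. So there is a surjection
$$\mathfrak t\to\mathrm{gr}\,\mathsf{Tw}\otimes\mathbb Q.$$
By Proposition 3.4, its composite with $\mathrm{gr}\,Z$ is the inclusion $\mathfrak t\subset\mathfrak t\otimes\mathbb C$. This proves part 1.

It also shows that $Z$ identifies the complexification of the rational Malcev Lie algebra $\mathfrak m$ of $\mathsf{Tw}$ with $\widehat{\mathfrak t\otimes\mathbb C}$.

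### 4.2. Descent to $\mathbb Q$

We use the familiar device of lifting the grading to a derivation. Let
$$1\to\exp\mathfrak m\to E\to\mathsf A\to1$$
be the extension obtained from $\mathsf H$ by completing the kernel. The map $Z$ embeds $E$ in $G\rtimes\mathsf A$.

Let $\partial$ be the degree derivation, and put $c(e)=(\partial h)h^{-1}$ when $e$ maps to $(h,a)$. Then
$$c(ee')=c(e)+\mathrm{Ad}_e\,c(e'),\qquad c(\exp x)=\frac{e^{\mathrm{ad}\,x}-1}{\mathrm{ad}\,x}\,\partial x\quad(x\in\mathfrak m).$$

Apply a $\mathbb Q$-linear retraction $\mathbb C\to\mathbb Q$ to the values of $c$ and $\partial$. This gives a cocycle $c_0:E\to\mathfrak m$ and a derivation $\partial_0$ of $\mathfrak m$ satisfying the same two identities.

The derivation $\partial_0$ acts by $k$ on $\mathrm{gr}_k\mathfrak m$, so its eigenspaces identify $\mathfrak m$ with $\hat{\mathfrak t}$. By the second identity, $c_0:\exp\mathfrak m\to\mathfrak m$ is bijective.

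For $m\in\exp\mathfrak m$, the equation $c_0(me)=0$ is equivalent to $c_0(m^{-1})=c_0(e)$. Hence the zeros of $c_0$ form a subgroup which maps isomorphically onto $\mathsf A$. For such a zero $e$ we have $c_0(eme^{-1})=\mathrm{Ad}_e\,c_0(m)$, so $\mathrm{Ad}_e$ commutes with $\partial_0$ and preserves the grading. Thus $E\cong\exp(\hat{\mathfrak t})\rtimes\mathsf A$, which proves part 2. ∎

## 5. Reducing the Main Theorem to a claim about cuts

By 2.1(c) and Lemma 2.2, the action of $\mathsf{Tw}$ on $\mathcal S$ gives a spectral sequence
$$E^2_{pq}=H_p(K;\mathcal H_q)\Longrightarrow H_{p+q}(\mathsf{Tw}).$$
Here $\mathcal H_q(\Gamma)=H_q(G_D)$ for any lift $D$ of $\Gamma$. A chain in $K$ carries the coefficient of its largest element.

### 5.1. Lemma

$H_0(K;\mathcal H_q)=\mathsf B_q$.

*Proof.* This group is the colimit of the presentations in Lemma 2.4. By 2.1(b), the simple systems compatible with a given symbol form a connected poset. So each symbol contributes one generator. Every relation (1) occurs in some simple system. ∎

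The Main Theorem therefore follows from the next statement.

### 5.2. Theorem

*The group $H_p(K;\mathcal H_q)$ vanishes for $p>0$ and is free abelian for $p=0$.*

We deduce it from a finite claim. For a set $\mathcal D$ of splits of $I$, define a cochain complex by
$$C^p(\mathcal D)=\bigoplus_{T\subset\mathcal D,\ |T|=p}H^*(M_T),$$
where $T$ runs over trees, including the empty one. The differential is the alternating sum of the restrictions to smaller faces.

Call $\mathcal D$ *pure* if this complex has cohomology only in degree $p=0$. By universal coefficients, the dual complex then has free homology concentrated in degree zero.

### 5.3. Proposition

*Let $w_{ij}=w_{ji}\geq0$ be weights on $I$, and put $f(A)=\sum_{i\in A,\,j\notin A}w_{ij}$. Assume that distinct splits have distinct values of $f$. Let $r_{ij}=r_{ji}\le\min(f(i),f(j))$. Then*
$$\mathcal D=\{A:\ f(A)<r_{ij}\text{ for some }i\in A,\ j\notin A\}$$
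*is pure.*

This is proved in §6.

### 5.4. Proof of Theorem 5.2

**A norm on spheres.** Enumerate the nontrivial conjugacy classes of $F_g$, or its nontrivial elements if $b=1$, as $\gamma_1,\gamma_2,\dots$. Let $\|\gamma\|$ be word length in a fixed basis.

Let $\ell_S(\gamma)$ count the crossings of the edge $S$ by the reduced loop representing $\gamma$ in any marked graph containing $S$. For $b=1$ the loop starts and ends at the leg. Put
$$|S|=\sum_k\epsilon^k\,\ell_S(\gamma_k)/\|\gamma_k\|,\qquad0<\epsilon<1.$$

The coefficients of this power series are bounded, and distinct spheres have distinct length functions [CM]. There are countably many spheres, so we can choose $\epsilon$ for which they have distinct norms.

A *rose* is a simple system of $g$ spheres, and its norm is the sum of their norms. Only finitely many roses have norm below a given bound. Indeed, such a bound limits the lengths of the words of length at most two, which leaves finitely many roses [CV, V]. List the roses as $R_1,R_2,\dots$ by nondecreasing norm.

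**The filtration.** The roses contained in $\Gamma\in K$ are the complements of its spanning trees. The edges have distinct norms, so exactly one of these roses has least norm. Let $K_m$ consist of those $\Gamma$ for which it is one of $R_1,\dots,R_m$. The subposets $K_m$ are closed under adding spheres, and they exhaust $K$.

Fix $R=R_m$. Let $I$ consist of its $2g$ half-edges $a,\bar a$, together with the leg if there is one. The simple systems containing $R$ are the trees on $I$.

A reduced loop crosses a split once for each of its turns in $R$ whose two half-edges the split separates. So the norm of a split is a function $f$ as in Proposition 5.3, and $f(a)=f(\bar a)=|a|$.

By the exchange criterion for spanning trees, $R$ fails to be the least rose of $R\cup T$ exactly when some $A\in T$ separates a pair $a,\bar a$ with $f(A)<|a|$. These splits form the set $\mathcal D$ of Proposition 5.3, with $r_{a\bar a}=|a|$ and all other $r_{ij}=0$.

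**The layers.** The relative chains of $(K_m,K_{m-1})$ are the chains of trees on $I$ whose smallest member contains no split from $\mathcal D$. By 2.3, the coefficient system on these trees is
$$T\longmapsto H_*(M_T)\otimes H_*\big((S^1)^{g+b}\big).$$

Cover the poset of trees meeting $\mathcal D$ by the subposets $\{T:A\in T\}$, $A\in\mathcal D$. Each nonempty intersection has a least element $T$, so its homology is the coefficient at $T$, placed in degree zero. The same holds for the poset of all trees, with $T=\emptyset$.

Mayer–Vietoris now identifies $H_*(K_m,K_{m-1};\mathcal H_*)$ with the homology of the dual of $C(\mathcal D)$, tensored with $H_*((S^1)^{g+b})$. By Proposition 5.3 this is free and concentrated in degree $p=0$.

Induction on $m$ shows that $H_p(K_m;\mathcal H_q)=0$ for $p>0$, and that the groups $H_0(K_m;\mathcal H_q)$ form a chain of injections with free quotients. Passing to the union proves the theorem. ∎

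## 6. Proof of Proposition 5.3

### 6.1. Step 1: reduction to maximal thresholds

Let $\mathcal D^+\supset\mathcal D$ be the family defined by $r_{ij}=\min(f(i),f(j))$. Assume that all families of this maximal kind are pure. We deduce the proposition by induction on $|I|$, and then on $|\mathcal D^+\setminus\mathcal D|$.

Choose $A\in\mathcal D^+\setminus\mathcal D$ with least $f(A)$. Choose $i\in A$ and $j\notin A$ with $f(A)<\min(f(i),f(j))$. Raising $r_{ij}$ to just above $f(A)$ changes $\mathcal D$ into $\mathcal D\cup\{A\}$. That family is pure by induction.

Now collapse either side of $A$ to one element, adding the weights and taking maxima of the thresholds. This gives two smaller instances of the proposition. The required bound on thresholds at the new element holds because $A\notin\mathcal D$.

Let $\mathcal D_1,\mathcal D_2$ be their families. Together they consist of the members of $\mathcal D$ compatible with $A$. The face of $A$ is a trivial circle bundle over the product of the two smaller moduli spaces. So there is an exact sequence
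$$0\to C(\mathcal D_1)\otimes C(\mathcal D_2)\otimes H^*(S^1)[-1]\to C(\mathcal D\cup\{A\})\to C(\mathcal D)\to0,$$
where $[-1]$ raises $p$ by one. The left term has cohomology only for $p=1$, and the middle term only for $p=0$. Hence $\mathcal D$ is pure.

### 6.2. Step 2: choosing a root

Write $I=\{0,1,\dots,n\}$ with $f(0)\ge f(1)\ge\dots\ge f(n)$, and take $0$ as the root. Then
$$\mathcal D^+=\{\emptyset\ne A\subset[n]:\ f(A)<f(\min A)\}.$$
Neither $[n]$ nor a singleton satisfies this inequality.

For nonempty $A,B\subset[n]$ with $\min A\le\min B$, define their *uncrossing* to be the pair
$$\begin{cases}A\cup B,\ \ A\cap B&\text{if }\min B\in A,\\ A\setminus B,\ \ B\setminus A&\text{if }\min B\notin A.\end{cases}$$
In both cases the two new sets have minima $\min A$ and $\min B$. Call a family of nonempty subsets of $[n]$ *uncrossable* if, for any two of its members, it contains at least one set of their uncrossing.

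For a cut function, both $f(A\cup B)+f(A\cap B)$ and $f(A\setminus B)+f(B\setminus A)$ are at most $f(A)+f(B)$. Hence $\mathcal D^+$ is uncrossable.

A *nest* $\mathcal N$ is a set of nonempty subsets of $[n]$, any two of which are nested or disjoint. It determines a rooted tree with one edge for each member. We allow singletons and $[n]$, which produce bivalent vertices. Put
$$\mathcal A(\mathcal N)=\bigotimes_vH^*\big(\mathrm{Conf}_{\mathrm{in}(v)}(\mathbb C)\big),$$
where $\mathrm{in}(v)$ is the set of inputs of the vertex $v$. Operadic composition makes $\mathcal A$ a functor on nests.

For any functor $\mathcal F$ on nests, let $C(\mathcal D;\mathcal F)$ be the sum of the groups $\mathcal F(\mathcal N)$, $\mathcal N\subset\mathcal D$, in degrees $|\mathcal N|$, with the alternating differential.

The Fulton–MacPherson space of $n$ points in $\mathbb C$ is the tangent circle bundle of the root over $M_I$. Therefore
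$$C(\mathcal D^+;\mathcal A)\cong C(\mathcal D^+)\otimes H^*(S^1).$$
It remains to prove the following.

**Claim.** *If $\mathcal D$ is uncrossable, then $C(\mathcal D;\mathcal A)$ has cohomology only in degree zero.*

We use induction on $n$. If $\{n\}\in\mathcal D$, the complex is acyclic, because $\{n\}$ can be added to any nest without changing $\mathcal A$. The remaining case with $n=1$ is $\mathcal D=\emptyset$, which is clear. So assume that $n\geq2$ and $\{n\}\notin\mathcal D$.

### 6.3. Step 3: filtering by the edge at the last leaf

Deleting $n$ from all members of a nest $\mathcal N\subset\mathcal D$ gives a nest $\mathcal N'$ on $[n-1]$. Put $\mathcal A'(\mathcal N)=\mathcal A(\mathcal N')$.

Let $u$ be the vertex carrying the leaf $n$. By the Fadell–Neuwirth fibration, $\mathcal A(\mathcal N)$ is a free $\mathcal A'(\mathcal N)$-module. A basis consists of $1$ and one class of degree one for each other branch hanging from $u$.

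Consider the image of the Arnold class $w_{xn}$, for $x<n$. If $x$ lies below $u$, it is the basis element of the branch containing $x$. Otherwise it lies in $\mathcal A'(\mathcal N)$.

Let $\mathcal F_x\subset\mathcal A$ be the subfunctor generated over $\mathcal A'$ by $1,w_{1n},\dots,w_{xn}$. Then $\mathcal F_0=\mathcal A'$ and $\mathcal F_{n-1}=\mathcal A$. The quotient $\mathcal F_x/\mathcal F_{x-1}$ is a copy of $\mathcal A'(\mathcal N)$ when $x$ is the least leaf of a branch hanging from $u$, and is zero otherwise.

This condition on $x$ says exactly that every $A\in\mathcal N$ satisfies
$$\text{(i)}\ \ n\in A\Rightarrow x\in A,\qquad\text{(ii)}\ \ x\in A\text{ and }x\ne\min A\ \Rightarrow\ n\in A.$$
Let $\mathcal D_x\subset\mathcal D$ be the family of members satisfying (i) and (ii), and put $\mathcal D_0=\mathcal D$. We have filtered $C(\mathcal D;\mathcal A)$ with quotients $C(\mathcal D_x;\mathcal A')$, for $0\le x<n$.

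Each $\mathcal D_x$ is uncrossable, because (i) and (ii) pass to both sets of an uncrossing. We check the two cases.

*The case $\min B\in A$.* Condition (i) passes to unions and intersections. If $x\in A\cap B$ and $x>\min B$, then $n$ lies in both $A$ and $B$. Suppose that $x\in A\cup B$ and $x>\min A$. Either $x\in A$, and then $n\in A$; or $x\in B\setminus A$, and then $x\neq\min B$, so $n\in B$.

*The case $\min B\notin A$.* Here also $\min A\notin B$, so by symmetry it suffices to treat $A\setminus B$. Suppose that $n\in A\setminus B$. Then $x\in A$, so $x\neq\min B$, and (ii) for $B$ forces $x\notin B$. Suppose instead that $x\in A\setminus B$ and $x\neq\min A$. Then $n\in A$, and (i) for $B$ forces $n\notin B$.

### 6.4. Step 4: deleting the last leaf

Let $\mathcal E$ be any of the families $\mathcal D_x$, and put $\mathcal E'=\{A\setminus\{n\}:A\in\mathcal E\}$. Deleting $n$ preserves minima and commutes with uncrossing, so $\mathcal E'$ is uncrossable.

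We show that pull-back along the simplicial map $A\mapsto A\setminus\{n\}$ is a quasi-isomorphism
$$C(\mathcal E';\mathcal A)\longrightarrow C(\mathcal E;\mathcal A').\tag{5}$$

Fix a nest $\mathcal M\subset\mathcal E'$ and consider its tree, with the legs omitted. The nests $\mathcal N$ with $\mathcal N'=\mathcal M$ and $\{n\}\notin\mathcal N$ correspond to the vertices and edges of this tree, according to where the leaf $n$ is attached. Those contained in $\mathcal E$ form a subcomplex $Y(\mathcal M)$.

Each edge $A\in\mathcal M$ restricts $Y(\mathcal M)$ as follows.

* If both $A$ and $A\cup\{n\}$ lie in $\mathcal E$, there is no restriction.
* If only $A\cup\{n\}$ does, the leaf must lie in the subtree below the open edge $A$.
* If only $A$ does, the leaf must lie in the complementary subtree.

Two of these subtrees could be disjoint in only two ways.

1. The sets $A,B$ are disjoint, and both force the leaf below. Uncrossing $A\cup\{n\}$ and $B\cup\{n\}$ puts $A$ or $B$ in $\mathcal E$, a contradiction.
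2. We have $A\subset B$, where $A$ forces the leaf below and $B$ forces it outside. Uncrossing $B$ and $A\cup\{n\}$ puts $B\cup\{n\}$ or $A$ in $\mathcal E$, again a contradiction.

Pairwise intersecting subtrees of a tree have a common point. So $Y(\mathcal M)$ is a nonempty tree.

Filter both sides of (5) by $|\mathcal M|$. On associated graded complexes, (5) is the sum of the inclusions of constants
$$\mathcal A(\mathcal M)\to C^*_{\mathrm{cell}}\big(Y(\mathcal M);\mathcal A(\mathcal M)\big).$$
These are quasi-isomorphisms, and hence so is (5).

By induction on $n$, every quotient $C(\mathcal D_x;\mathcal A')$ from Step 3 has cohomology only in degree zero. The same is therefore true of $C(\mathcal D;\mathcal A)$. This proves the Claim, and with it Proposition 5.3, Theorem 5.2, the Main Theorem and Theorem B. ∎

## References

[BK] B. Bakalov, A. Kirillov Jr., *Lectures on tensor categories and modular functors*, Amer. Math. Soc., 2001.

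[BBW] M. Borinsky, B. Brück, T. Willwacher, *Weight 2 cohomology of graph complexes of cyclic operads and the handlebody group*, arXiv:2308.16845.

[CIW] R. Campos, N. Idrissi, T. Willwacher, *Configuration spaces of surfaces*, arXiv:1911.12281.

[CM] M. Culler, J. Morgan, *Group actions on $\mathbb R$-trees*, Proc. London Math. Soc. 55 (1987).

[CV] M. Culler, K. Vogtmann, *Moduli of graphs and automorphisms of free groups*, Invent. Math. 84 (1986).

[De] P. Deligne, *Le groupe fondamental de la droite projective moins trois points*, in: Galois groups over $\mathbb Q$, Springer, 1989.

[Dr] V. Drinfeld, *On quasitriangular quasi-Hopf algebras and a group closely connected with $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$*, Leningrad Math. J. 2 (1991).

[FM] Q. Faes, G. Massuyeau, preprint on Johnson–Morita theory for the handlebody group, 2024.

[Ge] E. Getzler, *Batalin–Vilkovisky algebras and two-dimensional topological field theories*, Comm. Math. Phys. 159 (1994).

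[Gi] J. Giansiracusa, *The framed little 2-discs operad and diffeomorphisms of handlebodies*, J. Topol. 4 (2011).

[GS] J. Giansiracusa, P. Salvatore, *Cyclic operad formality for compactified moduli spaces of genus zero surfaces*, Trans. Amer. Math. Soc. 364 (2012).

[HM] K. Habiro, G. Massuyeau, *The Kontsevich integral for bottom tangles in handlebodies*, Quantum Topol. 12 (2021).

[Hai] R. Hain, *Infinitesimal presentations of the Torelli groups*, J. Amer. Math. Soc. 10 (1997).

[HP] L. Hainaut, D. Petersen, *Top weight cohomology of moduli spaces of Riemann surfaces and handlebodies*, preprint, 2023.

[Hat] A. Hatcher, *Homological stability for automorphism groups of free groups*, Comment. Math. Helv. 70 (1995).

[HV] A. Hatcher, K. Vogtmann, *Homology stability for outer automorphism groups of free groups*, Algebr. Geom. Topol. 4 (2004).

[He] D. Hejhal, *On Schottky and Teichmüller spaces*, Adv. Math. 15 (1975).

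[KSV] T. Kimura, J. Stasheff, A. Voronov, *On operad structures of moduli spaces and string theory*, Comm. Math. Phys. 171 (1995).

[Lu] E. Luft, *Actions of the homeotopy group of an orientable 3-dimensional handlebody*, Math. Ann. 234 (1978).

[Mc1] D. McCullough, *Twist groups of compact 3-manifolds*, Topology 24 (1985).

[Mc2] D. McCullough, *Virtually geometrically finite mapping class groups of 3-manifolds*, J. Differential Geom. 33 (1991).

[M] S. Merkulov, *A hypergraph model for the cyclic BV operad and its applications*, arXiv:2603.23368.

[PW] D. Petersen, R. Wade, *The handlebody group is a virtual duality group*, preprint, 2024.

[V] K. Vogtmann, *Contractibility of Outer space: reprise*, Adv. Stud. Pure Math. 73 (2017).

[WGMV] D. Williamson, M. Goemans, M. Mihail, V. Vazirani, *A primal-dual approximation algorithm for generalized Steiner network problems*, Combinatorica 15 (1995).
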